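# The homotopy limit problem for finite categories, and group completions of finite monoids

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that Thomason's homotopy limit problem has a positive solution, after $p$-completion, for every action of a finite $p$-group on a finite category in which idempotents split. This holds both unstably and stably, so the Sullivan and Segal conjectures extend from finite complexes and finite groups to all finite categories. We also extend Quillen's $F$-isomorphism theorem to finite categories. As an application, the group completion of a finite monoid is either a discrete finite group or has torsion in infinitely many homotopy groups.

## 1. Introduction

The group completion of a monoid $M$ is $M^{\rm gp}=\Omega BM$, where $BM=|\mathbf BM|$ is the realization of the one-object category $\mathbf BM$. For $\mathbb E_n$-monoids with $n\ge2$, Lehner [Le] computes it from the action category $\mathbf EM\to\mathbf BM$ and its fibre powers, and deduces that $\Omega M^{\rm gp}$ is a colimit of automorphism groups. Without commutativity the situation is very different: every connected homotopy type is $BM$ for some discrete monoid $M$ [McD].

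Even finite monoids are very flexible. After work of Sweeney [Sw] and Martinian–Steinberg [MS], Ben-Bassat [BB] proved Fiedorowicz's conjecture that every simply connected finite complex is $BM$ for a finite monoid $M$. Sweeney also found finite monoids with $H_i(BM;\mathbb Z)=\mathbb Z^{2^{i-2}}$ for all $i\ge2$, and refuted Nico's conjecture that the subgroups of a finite monoid determine its cohomology in high degrees.

We show that the subgroups nevertheless exert strong control, for finite monoids and for all finite categories. The main result answers, for finite categories, the question that Thomason [T2] isolated as common to the Segal, Sullivan and Quillen–Lichtenbaum conjectures: when does realization commute with homotopy fixed points?

### Statements

A category is *finite* if it has finitely many morphisms, and *Karoubian* if its idempotents split. The idempotent completion of a finite category is finite and has the same homotopy type. For a monoid, the automorphism groups in the idempotent completion are the maximal subgroups.

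Fix a prime $p$. We write $H^*$ for mod $p$ cohomology and $X^\wedge_p$ for Bousfield–Kan completion. For a set $T$, let $\mathbf ET$ be the groupoid with object set $T$ and exactly one morphism between any two objects. If a finite group $P$ acts on $C$ and $H\le P$, put
$$C^{hH}=\operatorname{Fun}(\mathbf EP,C)^H .$$
The functor $C\to\operatorname{Fun}(\mathbf EP,C)$ is equivariant and is an equivalence of underlying categories. This gives Thomason's map $|C^{hP}|\to|C|^{hP}$.

**Theorem A.** Let a finite $p$-group $P$ act on a finite Karoubian category $C$. Then
$$|C^{hP}|^\wedge_p\longrightarrow (|C|^\wedge_p)^{hP}$$
is an equivalence. In particular, $\operatorname{Map}(BP,|C|^\wedge_p)\simeq|\operatorname{Fun}(\mathbf BP,C)|^\wedge_p$.

**Theorem B.** Under the same hypotheses, let $E$ be the genuine $P$-spectrum $\Sigma^\infty|\operatorname{Fun}(\mathbf EP,C)|_+$. Then $E^P\to E^{hP}$ is a $p$-adic equivalence. Thus, after $p$-completion,
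$$(\Sigma^\infty|C|_+)^{hP}\simeq\bigvee_{(H)}\Sigma^\infty\big(|C^{hH}|_{h(N_PH/H)}\big)_+ ,$$
where $(H)$ runs over the conjugacy classes of subgroups of $P$.

By the equivariant Barratt–Priddy–Quillen theorem [GM], the two sides of this formula are $K(S)^{hP}$ and $K(S^{hP})$, where $S$ is the free symmetric monoidal category on $C$.

For the next theorem, let $r$ be the largest $p$-rank of an automorphism group in $C$. Let $\mathcal A_p(C)$ be the finite category of pairs $(V,c)$, where $V=(\mathbb Z/p)^k$ with $k\le 2r$, and $c\in\pi_0\operatorname{Fun}(\mathbf BV,C)$. A morphism $(V,c)\to(V',c')$ is a homomorphism $\alpha\colon V\to V'$ with $\alpha^*c'=c$.

**Theorem C.** Let $C$ be a finite Karoubian category.

1. There is an $N$ such that, for every ring spectrum $R$, the kernel $I$ of $R^*|C|\to\prod_xR^*B\operatorname{Aut}(x)$ satisfies $I^N=0$. In particular, $H^{>0}(|C|;\mathbb Q)$ is a nilpotent ideal.
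2. The map $H^*|C|\to\lim_{(V,c)\in\mathcal A_p(C)}H^*BV$ is an $F$-isomorphism. That is, homogeneous elements of the kernel are nilpotent, and every homogeneous element of the target has some $p^k$-th power in the image.

**Theorem D.** Let $M$ be a finite monoid.

1. For each prime $p$, either $\pi_n(M^{\rm gp})_{(p)}=0$ for all $n\ge1$, or $\pi_n(M^{\rm gp})$ has an element of order $p$ for infinitely many $n$.
2. If $M^{\rm gp}$ has the homotopy type of a finite complex, then it is homotopy discrete.
3. If $BM$ is a homotopy commutative $H$-space, then $M^{\rm gp}$ is homotopy discrete. This applies whenever the $\mathbb E_1$-structure on $M^{\rm gp}$ extends to an $\mathbb E_3$-structure.

So no finite monoid has classifying space $\mathbb{CP}^\infty$, $K(\mathbb Z/p,2)$, $BGL(\mathbb F_q)^+$, or $BG$ for a compact Lie group $G$ of positive dimension. The bound $\mathbb E_3$ is sharp, because $S^3\simeq\Omega\mathbb{HP}^\infty$ is the classifying space of a finite monoid [Sw].

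Both hypotheses on $C$ in Theorem A are needed. Let $C$ be either an infinite poset with $|C|\simeq B\mathbb Z/p$, or the monoid obtained by adjoining a new identity to $\mathbb Z/p$. In both cases $\operatorname{Fun}(\mathbf B\mathbb Z/p,C)=C$ is connected, while $\operatorname{Map}(B\mathbb Z/p,|C|^\wedge_p)$ has $p$ components.

### Previous results

For finite posets, Theorem A is the generalized Sullivan conjecture for finite complexes, due to Miller, Dwyer–Miller–Neisendorfer, Carlsson and Lannes [Mi, DMN, C2, La]. For finite groups it goes back to Dwyer–Zabrodsky and Lannes [DZ, La]. Broto–Levi–Oliver [BLO, §4] treat linking systems, and homotopy colimits over finite categories whose higher limits vanish above a fixed degree. Sweeney's examples have no such bound, even rationally.

Theorem B for a point is Carlsson's theorem [C1]. For groupoids it is due to Lewis–May–McClure and May–Snaith–Zelewski [LMM, MSZ]. Theorem C(2) for groups is Quillen's theorem [Q]. When $BM$ is a simply connected finite complex, Theorem D(1) is Serre's conjecture, proved by McGibbon–Neisendorfer [MN].

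To my knowledge, Theorems A–D are new for general finite categories and monoids. Lannes's theory and Carlsson's theorem are inputs to the proofs.

### Method

We resolve $C$ by a variant of the Čech nerve of Lehner's action category. The first term is homotopy equivalent to a finite groupoid, and all terms are finite categories. The key result, Theorem 2.1, says that this resolution converges nilpotently. This is descendability in the sense of [MNN], whose prototype is Carlson's theorem for finite groups [Ca].

The higher terms are no simpler than $C$, but they enter with a suspension. So if a comparison map is an isomorphism in a range of degrees for all finite categories, then it is an isomorphism in a larger range for all finite categories. Induction on the range proves Theorems A and B.

## 2. The nilpotence theorem

For a diagram of spaces $A$, let $a\colon S^0\to\widetilde A$ be the cofibre of $A_+\to S^0$.

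**Theorem 2.1.** Let $D$ be a finite Karoubian category. Let $A$ be a $D$-diagram of spaces with $A(x)^{h\operatorname{Aut}(x)}\neq\emptyset$ for every object $x$. Then for some $N$ the map
$$\Sigma^\infty a^{\wedge N}\colon\Sigma^\infty S^0\to\Sigma^\infty\widetilde A^{\wedge N}$$
is null in $\operatorname{Fun}(D,\mathrm{Sp})$.

*Proof.* We model $\operatorname{Fun}(D,\mathrm{Sp})$ by strict diagrams of spectra of simplicial sets, with objectwise stable equivalences. Call a diagram $F$ *nilpotent* if $F\to F\wedge\widetilde A^{\wedge n}$ is null for some $n$. We must show that the unit is nilpotent. If it is, then every diagram is. We use three observations.

**(i) Nilpotent diagrams are closed under extensions.** Let $F'\to F\to F''$ be a cofibre sequence whose outer terms are nilpotent with exponents $n'$ and $n''$. Then $F\to F\wedge\widetilde A^{\wedge n'}$ factors through $F''$. Its composite with $a^{\wedge n''}$ therefore factors through the null map $F''\to F''\wedge\widetilde A^{\wedge n''}$.

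**(ii) If a diagram of spaces $B$ maps to $A$, then $\Sigma^\infty B_+$ is nilpotent.** Indeed, the first map in the cofibre sequence $(B\times A)_+\to B_+\to B_+\wedge\widetilde A$ has a section.

**(iii) Change of category.** Let $S$ be a functor from $D$ to finite pointed sets. Let $D_S$ be the category of pairs $(x,s)$ with $s\in S(x)\setminus\{*\}$, whose morphisms $(x,s)\to(x',s')$ are the maps $f\colon x\to x'$ with $f(s)=s'$. The projection $q\colon D_S\to D$ is faithful.

The category $D_S$ is finite and Karoubian: if an idempotent of $(x,s)$ splits in $D$ as $x\xrightarrow{r}y\xrightarrow{i}x$, then it splits through $(y,r(s))$. The diagram $q^*A$ satisfies the hypothesis of the theorem, since homotopy fixed points restrict along group homomorphisms.

For a $D_S$-diagram $F$ of spectra, put
$$(q_\sharp F)(x)=\bigvee_{s\in S(x)\setminus\{*\}}F(x,s).$$
A morphism $f$ acts on the summand $s$ by $F(f)$ if $f(s)\ne*$, and by the zero map otherwise. The functor $q_\sharp$ preserves objectwise equivalences and the zero object, so it preserves null maps. There is a natural isomorphism $q_\sharp(F\wedge q^*K)\cong q_\sharp F\wedge K$ for diagrams $K$ of pointed spaces. Hence, if the theorem holds for $D_S$, then every diagram of the form $q_\sharp F$ is nilpotent.

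**The induction.** Call $y$ a *proper retract* of $x$, written $y<x$, if there are $i\colon y\to x$ and $r\colon x\to y$ with $ri=1$ and $ir\ne1$. Then $\operatorname{End}(y)$ has fewer elements than $\operatorname{End}(x)$. So there is a largest number $\ell(D)$ of terms in a chain of proper retracts. Faithful functors preserve proper retracts, so $\ell(D_S)\le\ell(D)$.

We induct on $\ell(D)$. If $\ell(D)=0$, then $D$ is empty and there is nothing to prove.

*First suppose that $D$ is strongly connected*, meaning that all its morphism sets are nonempty. Choose an object $e$ with the fewest endomorphisms. Since idempotents split, the identity is the only idempotent of the finite monoid $G=\operatorname{End}(e)$. So $G$ is a group.

Every morphism $e\to x$ is a split monomorphism, because its composite with any $x\to e$ lies in $G$. Thus $G$ acts freely on $D(e,x)$, and $e<x$ unless $x\cong e$. Put
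$$B(x)=D(e,x)/G .$$
This is a nonempty finite set, and it is a single point if $x\cong e$. As the action is free, $B$ is the homotopy quotient of $D(e,-)$ by $G$. Hence $\operatorname{Map}(B,A)\simeq A(e)^{hG}\neq\emptyset$. By (ii), $\Sigma^\infty B_+$ is nilpotent.

Let $K_k(x)$ be the nerve of the poset of nonempty subsets of $B(x)$ with at most $k$ elements. Taking images of subsets makes $K_k$ a functor. We have $K_1=B$, and $K_k$ is objectwise contractible for large $k$. By (i), it suffices to show that $\Sigma^\infty(K_k/K_{k-1})$ is nilpotent for $k\geq2$.

Let $S(x)$ consist of the $k$-element subsets of $B(x)$ and a basepoint. A morphism sends a subset to its image if the image has $k$ elements, and to the basepoint otherwise. Then $\Sigma^\infty(K_k/K_{k-1})=q_\sharp F$, where $F(x,T)$ is the suspension spectrum of the barycentrically subdivided simplex on $T$ modulo its boundary.

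Since $k\ge2$, no object of $D_S$ lies over an object isomorphic to $e$. So the image in $D$ of any chain of proper retracts in $D_S$ can be lengthened by adding $e$ at the bottom. Therefore $\ell(D_S)<\ell(D)$, and (iii) applies by induction.

*Now let $D$ be arbitrary.* Order its strongly connected components $D_1,\dots,D_t$ so that there are no morphisms from $D_j$ to $D_i$ for $i<j$. Let $U_i\subset S^0$ be the subdiagram equal to $S^0$ on the $D_j$ with $j\ge i$, and to the basepoint elsewhere. For $S=U_i/U_{i+1}$ we have $D_S=D_i$ and $\Sigma^\infty S=q_\sharp\Sigma^\infty S^0$. The theorem holds for $D_i$ by the first case. So the unit $\Sigma^\infty U_1$ is nilpotent by (iii) and (i). ∎

## 3. The resolution by action categories

Let $C$ be a small category, and write $\operatorname{core}C$ for its maximal subgroupoid. The groupoids
$$A(y)=\operatorname{core}(C_{/y})$$
are functorial in $y$ by composition. For a finite set $I$, let $C_I$ be the Grothendieck construction of $y\mapsto A(y)^I$.

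Explicitly, an object of $C_I$ is a family $(f_i\colon x_i\to y)_{i\in I}$. A morphism consists of a map $h\colon y\to y'$ and isomorphisms $g_i\colon x_i\to x_i'$ with $hf_i=f_i'g_i$. When $C=\mathbf BM$ and $M$ has no nontrivial units, these are Lehner's action category $\mathbf EM$, his double action category $\mathbf GM$, and their higher analogues.

We record three elementary properties.

* If $C$ is finite and Karoubian, so is $C_I$. An idempotent has all $g_i=1$, and a splitting of $h$ splits it.
* The construction $C\mapsto C_I$ preserves equivalences. It commutes with strict fixed points of group actions, and with $\operatorname{Fun}(\mathcal G,-)$ for groupoids $\mathcal G$. The same holds for $\operatorname{core}$.
* The functor $\iota\colon\operatorname{core}C\to C_{\{1\}}$, $x\mapsto1_x$, is a natural homotopy equivalence. The source functor $s$ satisfies $s\iota=1$, and there is a natural transformation $\iota s\to1$.

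Define
$$J_n(C)=\Big(\coprod_{\emptyset\ne I\subset\{1,\dots,n\}}|C_I|\times\Delta^I\Big)\Big/\sim ,$$
where $\Delta^I$ is the simplex with vertex set $I$, and faces are glued along the projections $C_I\to C_{I'}$ for $I'\subset I$. Let $Q_n(C)$ be the cofibre of $J_n(C)_+\to|C|_+$. In particular, $Q_0(C)=|C|_+$.

**Proposition 3.1.** Let a finite group $P$, possibly trivial, act on a finite Karoubian category $C$.

1. $J_n(C)$ has a natural finite filtration. Its bottom stage is $P$-homotopy equivalent to a disjoint union of $n$ copies of $|\operatorname{core}C|$. Its other quotients are finite wedges of spaces $\Sigma^s|C_I|_+$ with $s=|I|-1\ge1$.
2. For $H\le P$ we have $Q_n(C)^H=Q_n(C^H)$, and this space is $(n-1)$-connected.
3. There is an $N$ such that, for all $n\geq 0$, the map $\Sigma^\infty Q_n(C)\to\Sigma^\infty Q_{n+N}(C)$ is null in $\operatorname{Fun}(\mathbf BP,\mathrm{Sp})$.

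*Proof.* For (1), filter by the cardinality of $I$.

By Thomason's theorem [T1], $|C_I|\simeq\operatorname{hocolim}_C|A|^I$, naturally in $C$ and $I$. So $J_n(C)$ is the homotopy colimit of the $n$-fold join of $|A|$, and
$$Q_n(C)\simeq\operatorname{hocolim}_C\widetilde A^{\wedge n}\tag{3.1}$$
as a pointed homotopy colimit. The map $Q_n\to Q_{n+1}$ is induced by $a$. Each $A(y)$ is nonempty, so $\widetilde A^{\wedge n}$ is objectwise $(n-1)$-connected. Applying this to $C^H$ proves (2).

For (3), let $D=P\ltimes C$. It has the objects of $C$, and a morphism $x\to y$ is a pair $(g,f\colon gx\to y)$ with $g\in P$. Idempotents have $g=1$, so $D$ is finite and Karoubian. The functor $A$ extends to $D$ by letting $(g,f)$ send $u\colon z\to x$ to $f\circ gu$.

The isomorphisms $z\to x$ form a contractible component of $A(x)$, and $\operatorname{Aut}_D(x)$ preserves this component. So Theorem 2.1 applies to $D$ and $|A|$. Now smash with $\widetilde A^{\wedge n}$ and apply the functor $\operatorname{hocolim}_C\colon\operatorname{Fun}(D,\mathrm{Sp})\to\operatorname{Fun}(\mathbf BP,\mathrm{Sp})$. ∎

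It will be convenient to make homotopy fixed points strict, using a form of the saturation condition of Merling and Schwede. Call a $P$-category $C$ *admissible* if it is finite and Karoubian, and
$$C^H\to\operatorname{Fun}(\mathbf ET,C)^H$$
is an equivalence for every $H\le P$ and every finite nonempty $H$-set $T$. In particular, $C^H\simeq C^{hH}$.

**Lemma 3.2.** If $C$ is a finite Karoubian $P$-category, then $\operatorname{Fun}(\mathbf EP,C)$ is admissible. If $C$ is admissible, then so are $\operatorname{core}C$, each $C_I$, and the $P/Z$-category $C^Z$ for each normal subgroup $Z$.

*Proof.* The projection $T\times P\to P$ has an $H$-equivariant section. So $\mathbf ET\times\mathbf EP\to\mathbf EP$ is an equivalence with equivariant inverse and equivariant natural isomorphisms. This gives the first claim.

The claims about $\operatorname{core}C$ and $C_I$ follow from the elementary properties above.

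The fixed point condition for $C^Z$ is the condition for $C$, applied to subgroups containing $Z$ and sets on which $Z$ acts trivially. Finally, an object of $C^{hZ}$ is an object $x$ with coherent isomorphisms $u_g\colon gx\to x$. If an idempotent of this object splits in $C$ as $ir$, then the isomorphisms $r\circ u_g\circ g(i)$ split it in $C^{hZ}$. So $C^Z\simeq C^{hZ}$ is Karoubian. ∎

## 4. Proof of Theorem A

Let $V$ be an elementary abelian $p$-group. Lannes's functor $T_V$ is left adjoint to $H^*BV\otimes-$ on unstable modules over the Steenrod algebra. A map $BV\times Y'\to Y$ induces $\lambda\colon T_VH^*Y\to H^*Y'$, and similarly for pairs. We use the following results from [La]; see also [Sc].

* **(L1)** $T_V$ is exact and commutes with suspension.
* **(L2)** For a finite group $\Gamma$, evaluation induces an isomorphism $T_VH^*B\Gamma\cong H^*|\operatorname{Fun}(\mathbf BV,\mathbf B\Gamma)|$.
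* **(L3)** If $H^*Y$ and $H^*Y'$ are finite in each degree and $\lambda$ is an isomorphism, then $(Y')^\wedge_p\to\operatorname{Map}(BV,Y^\wedge_p)$ is an equivalence.
* **(L4)** Suppose $Y$ is connected and nilpotent, $\pi_1Y$ is finite, and $H^*Y$ is finite in each degree. Then maps $BV\to Y$ are determined up to free homotopy by their effect on $H^*$.

**Theorem 4.1.** For every finite Karoubian category $C$, evaluation induces an isomorphism
$$\lambda_C\colon T_VH^*|C|\to H^*|\operatorname{Fun}(\mathbf BV,C)|.$$

*Proof.* Say that a map of graded vector spaces satisfies $(*_m)$ if it is bijective in degrees $<m$ and injective in degree $m$. Every $\lambda_C$ satisfies $(*_{-1})$, since both sides vanish in negative degrees. Assume that $\lambda_C$ satisfies $(*_m)$ for all finite Karoubian $C$. We prove the same for $(*_{m+1})$.

Fix $C$, and put $C'=\operatorname{Fun}(\mathbf BV,C)$. Since $(C')_I=\operatorname{Fun}(\mathbf BV,C_I)$, evaluation gives filtration-preserving maps $BV\times J_n(C')\to J_n(C)$. These induce
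$$\lambda_n\colon T_VH^*J_n(C)\to H^*J_n(C').$$
On the bottom stage of the filtration, the comparison map is an isomorphism by (L2). On each further quotient it is a sum of maps $\Sigma^s\lambda_{C_I}$ with $s\ge1$, so it satisfies $(*_{m+1})$. By (L1) and the five lemma, every $\lambda_n$ satisfies $(*_{m+1})$.

Take $N$ as in Proposition 3.1(3), and fix $n\ge\max(N,m+2)$. The map $Q_0(C)\to Q_n(C)$ is zero in reduced cohomology, so $H^*|C|\to H^*J_n(C)$ is injective. The map $Q_n(C)\to Q_{n+N}(C)$ is also zero in reduced cohomology. Comparing long exact sequences, the image of $H^*J_{n+N}(C)\to H^*J_n(C)$ lies in the submodule $H^*|C|$. Both statements persist after applying the exact functor $T_V$.

Consider the commutative diagram
$$\begin{array}{ccccc}
T_VH^*|C|&\to&T_VH^*J_{n+N}(C)&\to&T_VH^*J_n(C)\\
\downarrow{\scriptstyle\lambda_C}&&\downarrow{\scriptstyle\lambda_{n+N}}&&\downarrow{\scriptstyle\lambda_n}\\
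H^*|C'|&\to&H^*J_{n+N}(C')&\to&H^*J_n(C').
\end{array}$$
The top composite is injective, and $\lambda_n$ is injective in degrees $\le m+1$. So $\lambda_C$ is injective in these degrees.

Let $y\in H^d|C'|$ with $d\le m$. Its image in $H^dJ_{n+N}(C')$ equals $\lambda_{n+N}(z)$ for some $z$. The image of $z$ in $T_VH^*J_n(C)$ comes from some $x\in T_VH^*|C|$. Then $\lambda_C(x)$ and $y$ agree in $H^dJ_n(C')$. The bottom composite is injective in degree $d$ by Proposition 3.1(2), so $\lambda_C(x)=y$. ∎

*Proof of Theorem A.* By Lemma 3.2 we may assume that $C$ is admissible. We must show that $|C^P|^\wedge_p\to(|C|_p^\wedge)^{hP}$ is an equivalence.

First let $P=V=\mathbb Z/p$. Components of $C$ that $V$ does not preserve contribute to neither side, so we may assume that $C$ is connected. Put $D=V\ltimes C$, so that $|D|\simeq|C|_{hV}$. A finite $p$-group acts nilpotently on mod $p$ homology. The fibre lemma [BK, II.5.1] therefore gives a natural equivalence $(|C|^\wedge_p)_{hV}\simeq|D|^\wedge_p$ over $BV$. Thus $(|C|^\wedge_p)^{hV}$ is the homotopy fibre over the identity of
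$$\operatorname{Map}(BV,|D|^\wedge_p)\to\operatorname{Map}(BV,BV).$$
By Theorem 4.1 and (L3), the source is $|\operatorname{Fun}(\mathbf BV,D)|^\wedge_p$.

Consider the part of $\operatorname{Fun}(\mathbf BV,D)$ lying over the identity of $V$. Its objects are the sections $\sigma$ of $D\to\mathbf BV$. Since $V$ is abelian, each morphism out of $\sigma$ is uniquely a composite of some $\sigma(v)$ with a morphism lying over $1\in V$. So this part is
$$\mathbf BV\times C^{hV}\simeq\mathbf BV\times C^V .$$
The equivalence from right to left is adjoint to $\mathbf BV\times\mathbf BV\times C^V\to\mathbf BV\times C^V\to D$, given by multiplication and inclusion. Completing and taking fibres over $BV$ shows that the canonical map $|C^V|^\wedge_p\to(|C|^\wedge_p)^{hV}$ is an equivalence.

For general $P\neq 1$, choose a central subgroup $Z$ of order $p$. The canonical map factors as
$$|C^P|^\wedge_p\to(|C^Z|^\wedge_p)^{h(P/Z)}\to\big((|C|^\wedge_p)^{hZ}\big)^{h(P/Z)}\simeq(|C|^\wedge_p)^{hP}.$$
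The first map is an equivalence by Lemma 3.2 and induction on $|P|$. The second is an equivalence by the case just proved. ∎

## 5. Proof of Theorem B

Let $P$ be a finite $p$-group. For a pointed $P$-CW complex $Y$, put
$$\delta_P(Y)=\operatorname{cofib}\big((\Sigma^\infty Y)^P\to(\Sigma^\infty Y)^{hP}\big)\wedge\mathbb S/p .$$
This functor preserves cofibre sequences. We must show that $\delta_P(|C|_+)=0$ for admissible $C$. The formula in Theorem B then follows from the tom Dieck splitting. We call a spectrum *$m$-connective* if its homotopy groups vanish below degree $m$.

We begin with the known case of groupoids [LMM, MSZ], and recall how it follows from Carlsson's theorem that $\mathbb S^\Gamma\to\mathbb S^{h\Gamma}$ is a $p$-adic equivalence for finite $p$-groups $\Gamma$ [C1].

**Lemma 5.1.** If $\mathcal G$ is an admissible $P$-groupoid, then $\delta_P(|\mathcal G|_+)=0$.

*Proof.* Decompose $\pi_0\mathcal G$ into orbits. By the Wirthmüller isomorphism, we may replace $P$ by a stabilizer and assume that $\mathcal G$ is connected. Choose an object $x$, and put $\Gamma=\operatorname{Aut}_{P\ltimes\mathcal G}(x)$ and $\Pi=\operatorname{Aut}_{\mathcal G}(x)$. Then $\Gamma/\Pi=P$.

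The group $\Gamma$ acts on the contractible groupoid $\mathcal G_{x/}$ by $(g,f)\cdot u=gu\circ f^{-1}$. The subgroup $\Pi$ acts freely, with quotient $\mathcal G$. A subgroup $\Lambda\le\Gamma$ with $\Lambda\cap\Pi=1$ makes $x$ a homotopy fixed point for the image of $\Lambda$ in $P$. By admissibility, this is isomorphic to a strict fixed point, and such an isomorphism is a $\Lambda$-fixed object of $\mathcal G_{x/}$. So $U=|\mathcal G_{x/}|$ is the universal space for the family of subgroups meeting $\Pi$ trivially, and $|\mathcal G|=U/\Pi$.

Suppose $\Gamma$ is a $p$-group. By the relative tom Dieck splitting [LMS, V.11], $\Sigma^\infty(U/\Pi)_+$ is a retract of the genuine $P$-spectrum $\mathbb S^\Pi$. Both the composite and the second map in
$$\mathbb S^\Gamma=(\mathbb S^\Pi)^P\to(\mathbb S^\Pi)^{hP}\to(\mathbb S^{h\Pi})^{hP}=\mathbb S^{h\Gamma}$$
are $p$-adic equivalences by Carlsson's theorem. So the first map is one too, which proves this case.

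In general, choose a Sylow $p$-subgroup $\Gamma'\le\Gamma$ and put $\Pi'=\Gamma'\cap\Pi$. Then $\Gamma'/\Pi'=P$, and $\delta_P((U/\Pi')_+)=0$ by the previous paragraph. The map $U/\Pi'\to U/\Pi$ is a $P$-equivariant covering of degree $d$ prime to $p$. On $H$-fixed points, all its fibres have cardinality congruent to $d$ modulo $p$.

Hence the equivariant transfer followed by the projection is a mod $p$ homology isomorphism on all geometric fixed points. So $\Sigma^\infty(U/\Pi)_+\wedge\mathbb S/p$ is a retract of $\Sigma^\infty(U/\Pi')_+\wedge\mathbb S/p$, and the lemma follows. ∎

**Lemma 5.2.** Suppose there is an $m\in\mathbb Z$ such that $\delta_P(|C|_+)$ is $m$-connective for all admissible $P$-categories $C$. Then all these spectra vanish.

*Proof.* It suffices to show that they are all $(m+1)$-connective. Fix $C$. By Proposition 3.1(1) and Lemmas 3.2 and 5.1, each $\delta_P(J_n(C)_+)$ is $(m+1)$-connective. Therefore
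$$\pi_m\delta_P(|C|_+)\to\pi_m\delta_P(Q_n(C))\tag{5.1}$$
is injective for every $n$.

Take $n\ge\max(m,1)$. By Proposition 3.1(2) and the tom Dieck splitting, $(\Sigma^\infty Q_n(C))^P$ is $n$-connective. So every element of $\pi_m\delta_P(Q_n(C))$ lifts to $\pi_m\big((\Sigma^\infty Q_n(C))^{hP}\wedge\mathbb S/p\big)$. By Proposition 3.1(3), it then maps to zero in $\pi_m\delta_P(Q_{n+N}(C))$. Thus the map (5.1) for $n+N$ is both injective and zero. ∎

It remains to find a uniform lower bound. For the group of order $p$ it comes from unstable theory. The following is a twisted version of the vanishing of negative stable homotopy of maps out of $BV$ studied by Lannes and Zarati [LZ].

**Lemma 5.3.** Let $V=\mathbb Z/p$, and let $Y$ be a pointed $V$-CW complex whose integral homology groups are finitely generated. Then $(\Sigma^\infty Y\wedge\mathbb S/p)^{hV}$ is $(-1)$-connective.

*Proof.* Let $k\ge1$, $W=Y\wedge(S^k\cup_pe^{k+1})$ and $F=\Omega^\infty\Sigma^\infty\Sigma W$. The homotopy group in degree $-k-1$ of the spectrum in question is $\pi_0F^{hV}$. This is the set of homotopy classes of sections of $F_{hV}\to BV$. Let $s_0$ be the section given by the basepoint, and let $s$ be any section.

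The Snaith splitting (see [LMS, VII.5]) is a natural equivalence
$$\Sigma^\infty F\simeq\bigvee_{j\ge1}\Sigma^\infty\big((\Sigma W)^{\wedge j}\big)_{h\Sigma_j},$$
so it is an equivalence of spectra with $V$-action. The permutation representation $\mathbb R^j$ has a trivial summand. Hence each space on the right is a suspension, with $V$ acting trivially on the suspension coordinate. Taking homotopy orbits shows that $\ker s_0^*\subset H^*F_{hV}$ is the suspension of an unstable module.

Such a module has no nonzero map to $H^*BV$. Indeed, the top operation on a class $x$ is $Sq^{|x|}$ if $p=2$, and $\beta^\epsilon P^i$ with $|x|=2i+\epsilon$ if $p$ is odd. It kills every class in a suspension, and no nonzero class in $H^*BV$.

So $s^*$ vanishes on $\ker s_0^*$, and hence $s^*=s_0^*$. The space $F_{hV}$ is connected and its homotopy groups are finite $p$-groups, so it is nilpotent and of finite type. By (L4), $s$ is freely homotopic to $s_0$.

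The map $\operatorname{Map}(BV,F_{hV})\to\operatorname{Map}(BV,BV)$ has a section induced by $s_0$, so it is onto on $\pi_1$ at $s_0$. By the exact homotopy sequence, $s$ and $s_0$ are homotopic as sections. ∎

*Proof of Theorem B.* For $|P|=p$, combine Lemmas 5.2 and 5.3 with the fact that $(\Sigma^\infty|C|_+)^P$ is connective.

For larger $P$, induct on the order. Choose a central subgroup $Z$ of order $p$, and let $C$ be admissible. Isotropy separation gives a cofibre sequence of spectra with $P/Z$-action
$$\Sigma^\infty(|C|_{hZ})_+\to(\Sigma^\infty|C|_+)^Z\to\Sigma^\infty|C^Z|_+ .$$
By the case of order $p$, the middle term agrees modulo $p$ with $(\Sigma^\infty|C|_+)^{hZ}$.

The space $|C|_{hZ}$ is the realization of the finite $P/Z$-category $(C\times\mathbf EP)/Z$. This category is equivalent to $Z\ltimes C$, so it is Karoubian. The category $C^Z$ is also finite and Karoubian. By Theorem B for $P/Z$, the homotopy $P/Z$-fixed points of both outer terms are connective modulo $p$.

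Hence $(\Sigma^\infty|C|_+)^{hP}\wedge\mathbb S/p$ is connective, and so is $\delta_P(|C|_+)$. This holds for every admissible $C$, so Lemma 5.2 completes the proof. ∎

## 6. Proof of Theorem C

**(1)** An element of $I$ vanishes on $J_1(C)\simeq|\operatorname{core}C|$, so it lifts to $\widetilde R^*Q_1(C)$. A product of $N$ such elements is therefore pulled back along
$$|C|_+\to(|C|_+)^{\wedge N}\to Q_1(C)^{\wedge N}.$$
By (3.1) and the diagonal functor $C\to C^N$, this map factors through $Q_0(C)\to Q_N(C)$. That map is stably null for the $N$ of Proposition 3.1(3). The rational statement follows because finite groups are rationally acyclic.

**(2)** We use the criterion of Lannes and Schwartz (see [HLS, Sc]): a map of unstable algebras is an $F$-isomorphism if $T_W$ takes it to an isomorphism in degree $0$ for every elementary abelian $p$-group $W$.

The functor $T_W$ preserves finite limits. So by (L2) and Theorem 4.1, it suffices to show that
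$$\operatorname*{colim}_{(V,c)\in\mathcal A_p(C)}\operatorname{Hom}(W,V)\to\pi_0\operatorname{Fun}(\mathbf BW,C),\qquad(V,c,\alpha)\mapsto\alpha^*c,$$
is bijective.

Let $\rho\colon\mathbf BW\to C$ be a functor. Then $W/\ker\rho$ has rank at most $r$. Choose any $K\le\ker\rho$ such that $W/K$ has rank at most $2r$. The induced functor $\mathbf B(W/K)\to C$ and the projection $W\to W/K$ define an element $\kappa(\rho)$ of the colimit. It does not depend on $K$, as one sees by mapping to $W/\ker\rho$, and it maps to $[\rho]$.

Every element $(V,[\sigma],\alpha)$ of the colimit equals $\kappa(\sigma\alpha)$: take $K=\ker\alpha$. Finally, if there is a natural transformation $\rho\to\rho'$, then $\kappa(\rho)=\kappa(\rho')$: take $K=\ker\rho\cap\ker\rho'$ for both. So $\kappa$ induces the inverse bijection. ∎

## 7. Group completions of finite monoids

**Proposition 7.1.** For every finite category $C$ and every basepoint, the pointed mapping space $\operatorname{Map}_*(\mathbb{CP}^\infty,|C|^\wedge_p)$ is contractible.

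*Proof.* We may assume that $C$ is Karoubian. The map $B\mathbb Z/p^\infty\to\mathbb{CP}^\infty$ is a mod $p$ homology equivalence, and $|C|^\wedge_p$ is local with respect to such maps. So Theorem A gives
$$\operatorname{Map}(\mathbb{CP}^\infty,|C|^\wedge_p)\simeq\operatorname*{holim}_k|\operatorname{Fun}(\mathbf B\mathbb Z/p^k,C)|^\wedge_p .$$
Let $p^t$ be the largest power of $p$ that is the order of an automorphism in $C$. Any action of $\mathbb Z/p^{k+t}$ on an object of $C$ is trivial on the subgroup $\mathbb Z/p^k$. Hence forgetting the action is a pro-isomorphism from the displayed tower to the constant tower $|C|^\wedge_p$. So evaluation at the basepoint, $\operatorname{Map}(\mathbb{CP}^\infty,|C|^\wedge_p)\to|C|^\wedge_p$, is an equivalence. ∎

*Proof of Theorem D.* The group $G=\pi_1BM$ is generated by the image of $M$. That image is a finite submonoid of a group, hence a subgroup, so $G$ is finite. The universal cover $X$ of $BM$ is the realization of the category of elements of the $M$-set $G$.

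Thus $X\simeq|C|$ for a finite Karoubian category $C$. The space $X$ is simply connected and of finite type, and $\Omega X$ is the identity component of $M^{\rm gp}$.

**(1)** We follow the obstruction argument of [MN], with Proposition 7.1 in place of Miller's theorem. Suppose that $Y=X_{(p)}$ is not contractible, and that $\pi_iY$ is torsion-free for large $i$.

Then there is an $n\ge2$ with $\pi_nY\ne0$ and $\pi_iY$ torsion-free for all $i>n$. We can choose $n\ge3$ unless $Y=K(\pi_2Y,2)$. In either case, the universal cover $W$ of the base component of $\Omega^{n-2}Y$ is an $H$-space, so its $k$-invariants vanish rationally.

Choose a map $\mathbb{CP}^\infty\to K(\pi_2W,2)$ that is nonzero on $\pi_2$. The obstructions to lifting it through the Postnikov tower of $W$ lie in the groups $H^{i+1}(\mathbb{CP}^\infty;\pi_iW)$ with $i\ge3$. These groups are torsion-free and the obstructions vanish rationally, so a lift to $W$ exists.

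The composite $\mathbb{CP}^\infty\to W\to\Omega^{n-2}X^\wedge_p$ is nonzero on $\pi_2$, because $\pi_nX_{(p)}\to\pi_nX^\wedge_p$ is injective. This contradicts Proposition 7.1.

For the other two parts we use a standard fact.

> $(\dagger)$ Let $Y$ be a connected, rationally acyclic $H$-space of finite type. If $H^*(Y;\mathbb F_p)$ is finite for every $p$, then $Y$ is contractible.

To see this, note that $H^*(Y;\mathbb F_p)$ has Euler characteristic $1$. By Borel's structure theorem, it is a tensor product of exterior and truncated polynomial algebras on one generator. Each nontrivial factor has Euler characteristic $0$ or at least $2$, so there are none. Thus $Y$ is acyclic and simple, hence contractible.

**(2)** If $\Omega X$ is a finite complex, then $H^*(X;\mathbb Q)$ is a polynomial algebra, by Borel's transgression theorem. Theorem C(1) forces it to be $\mathbb Q$. So $\Omega X$ is rationally acyclic, and it is contractible by $(\dagger)$.

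**(3)** Now $X$ is a homotopy commutative $H$-space. Fix $p$. By Borel's structure theorem, $H^*X$ is a tensor product of algebras on one generator. We claim that there are only finitely many factors.

The ring $\prod_xH^*B\operatorname{Aut}(x)$ is finitely generated, by the Evens–Venkov theorem. So Theorem C(1) shows that the nilradical of $H^*X$ is a nilpotent ideal. This bounds the number of exterior and truncated factors. The tensor product of the polynomial factors has no nilpotents, so it embeds in $\prod_xH^*B\operatorname{Aut}(x)$. Comparing growth rates bounds the number of polynomial factors. Thus $H^*X$ is Noetherian.

By the theorem of Broto and Crespo [BC, Cr], the $p$-completion of a simply connected $H$-space with Noetherian mod $p$ cohomology fits in a fibre sequence
$$K(\mathbb Z_p^d,2)\to X^\wedge_p\to Y,$$
where $Y$ is a simply connected $p$-complete $H$-space with finite mod $p$ cohomology.

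Suppose $d>0$, and choose an essential composite $B\mathbb Z/p\to\mathbb{CP}^\infty\to K(\mathbb Z_p^d,2)$. It becomes null in $X^\wedge_p$ by Proposition 7.1, so it lifts to $\Omega Y$. But $\operatorname{Map}_*(B\mathbb Z/p,Y)$ is contractible by Miller's theorem [Mi], which applies to nilpotent spaces with bounded mod $p$ homology. This is a contradiction. So $d=0$, and $H^*(X;\mathbb F_p)$ is finite for every $p$.

Hubbuck's torus theorem, in its mod $2$ form [Li], says that a simply connected homotopy commutative $H$-space with finite mod $2$ cohomology is mod $2$ acyclic. As $X$ has finite type, it is therefore rationally acyclic. By $(\dagger)$ it is contractible. ∎
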